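\documentclass[10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}[1]{\,\frac{d#1}{#1}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title{Partial Regularity and Tangent Maps for\\ Fractional Harmonic Maps of Arbitrary Order}
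\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that stationary critical points of $\int|(-\Delta)^{s/2}u|^2$ with values in a closed manifold are smooth outside a closed $\cH^{n-2s}$-null set, for every real order $0<s<n/2$. We also determine exactly the pairs $(n,s)$ for which tangent maps are always homogeneous. They include all $s\le2$ and all $n\le 2s+4$. For these pairs the singular set has dimension at most $n-\lfloor2s\rfloor-1$ if the map is minimizing or if $2s$ is not an integer. For all other pairs there are minimizers with spiral singularities. In place of a monotonicity formula, the proof of partial regularity uses a moving frame and a square function estimate with respect to the energy measure.\\[0.5ex]
{\bf Keywords:} Fractional harmonic maps, partial regularity, tangent maps, moving frames.\\
{\bf AMS Classification:} 58E20, 35B65, 35R11, 35S05.
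\end{abstract}

\tableofcontents

\section{Introduction}
By H\'elein's theorem \cite{Hel}, weakly harmonic maps from a surface into a closed smooth manifold $\cN\subset\R^N$ are smooth. In dimension $n>2$, stationary harmonic maps are smooth outside an $\cH^{n-2}$-null set \cite{Ev,Be,RS}, and minimizers are smooth outside a set of dimension $n-3$ \cite{SU}. For the energies
\begin{equation}\label{eq:energy}
\int_{\R^n}|(-\Delta)^{\frac s2}u|^2,\qquad u:\R^n\to\cN,
\end{equation}
the counterpart of H\'elein's theorem in the critical dimension $n=2s$ is known at every order. See Gastel and Scheven \cite{GS} for even $n$, Da Lio and Rivi\`ere \cite{DR,DL} for odd $n$, and Schikorra \cite{S11} for the local statement, proved with a moving frame.

Here we treat $n>2s$. The known results for stationary maps rest on monotonicity formulas. These are available for $s<1$ by extension to a half space \cite{MS,MPS}, for $s=2$ \cite{CWY,Wa,Sch}, and for $s=3$ in a bounded range of dimensions \cite{Bl}. For higher integer orders there are results under additional integrability assumptions \cite{AP}, and for minimizers into targets of simple topology \cite{Ga}. In the nonlocal setting, Schikorra \cite{S15} proved $\eps$-regularity for $s\le1$ assuming smallness on \emph{all} balls, and pointed out that both the orders $s>1$ and the lack of a monotonicity formula are obstacles. We know of no partial regularity theorem for any non-integer $s>1$.

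Throughout, $0<s<\frac n2$, $m:=n-2s$ and $\cL:=(-\Delta)^s$. We consider measurable $u:\R^n\to\cN$ which belong to $H^s_{loc}(D)$ for an open set $D$. If $v$ is another such map and $v-u$ has compact support in $D$, the difference of their energies is
\[
\mathcal E(v|u):=2\pr{\cL u}{v-u}+\|(-\Delta)^{\frac s2}(v-u)\|_2^2 .
\]
We call $u$ \emph{minimizing} in $D$ if always $\mathcal E(v|u)\ge0$. We call $u$ \emph{stationary} in $D$ if $\frac d{dt}\big|_{t=0}\mathcal E(v_t|u)=0$ for the following two kinds of variations: $v_t=\pi(u+t\varphi)$, where $\pi$ is the nearest point projection and $\varphi\in C_0^\infty(D,\R^N)$, and $v_t=u\circ\Psi_t$, where $\Psi_t$ is the flow of some $X\in C_0^\infty(D,\R^n)$. Minimizers are stationary. For $s\in\N$ the values outside $D$ play no role. The set $\sing u\subset D$ is the complement of the largest open set on which $u$ is smooth.

\begin{theorem}\label{th:reg}
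There is $\eps=\eps(n,s,\cN)>0$ with the following property. If $u$ is stationary in $B_1$ and $\|u-p\|_{H^s(B_1)}\le\eps$ for some $p\in\R^N$, then $u\in C^\infty(B_{1/2})$, with bounds independent of $u$. Moreover, every map which is stationary in $D$ satisfies
\[
\cH^{n-2s}(\sing u)=0 .
\]
\end{theorem}

The usual route to such a theorem is not available in general. For $\tau>0$ and $\ell\in\N_0$ set
\begin{equation}\label{eq:phase}
\Phi_\ell(\tau):=\sum_{j=0}^\infty\int_0^{2s}\!\!\int_0^m\frac{2\tau(\ell+2j+a+b)}{((\ell+2j+a+b)^2+\tau^2)^2}\,db\,da ,
\end{equation}
and consider the following condition on $(n,s)$:
\begin{equation}\label{P}\tag{P}
\Phi_\ell(\tau)<\pi\quad\text{for all $\ell$ and $\tau$.}
\end{equation}
We write $u_{x,r}(y):=u(x+ry)$. A \emph{tangent map} at $x$ is a weak limit in $H^s_{loc}(\R^n)$ of $u_{x,r_j}$, $r_j\to0$.

\begin{theorem}\label{th:dich}
\begin{itemize}
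\item[(i)] Assume \eqref{P}. If $u$ is stationary in $B_{16}(x)$, then $\sup_{r\le1}\|u_{x,r}\|_{H^s(B_1)}$ is bounded in terms of $\|u\|_{H^s(B_8(x))}$, and every tangent map at $x$ is homogeneous of degree zero.
\item[(ii)] If \eqref{P} fails, there is a map $|x|^{i\tau}Y(x/|x|)$, $\tau>0$, into a round sphere which is minimizing in $\R^n$. None of its tangent maps at $0$ is homogeneous.
\item[(iii)] Condition \eqref{P} holds if $s\le2$ or $n\le2s+4$. For each $s>2$ it fails for all large $n$.
\end{itemize}
\end{theorem}

For instance, for $s=3$ and $n\ge31$ there is a minimizer $|x|^{i\tau}$ with values in the circle. Under \eqref{P} we obtain the analogue of the Schoen--Uhlenbeck bound.

\begin{theorem}\label{th:dim}
Assume \eqref{P}. Let $u$ be minimizing in $D$, or let $u$ be stationary in $D$ and $2s\notin\N$. Then
\[
\dim_{\cH}\sing u\le n-\lfloor2s\rfloor-1,
\]
and $\sing u$ is discrete if the right-hand side is zero.
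\end{theorem}

For stationary maps this bound is attained, see Remark~\ref{rem:sharp}. We do not know whether it persists when \eqref{P} fails.

We now outline the proof of Theorem~\ref{th:reg}; precise definitions are in Section~\ref{s:pre}. Let $\Theta(x,r)$ be the scaled energy on $B_r(x)$, let $Z(x,r)$ be the part due to the radial derivative, and let $A(x,r)$ be the oscillation of $u$ in a weak norm. Stationarity gives monotonicity up to an error.

\begin{lemma}\label{la:crude}
If $u$ is stationary in $B_{2R}(x)$ and $r\le R$, then
\[
\Theta(x,r)+\int_r^RZ(x,t)\dl t\ls\Theta(x,R)+\int_r^RA(x,t)^2\dl t .
\]
\end{lemma}

Lemma~\ref{la:sign} shows that the error has the good sign when $\cL u$ is nearly homogeneous. To verify this we test the equation with a moving frame. Up to a rotation and small errors, we find
\[
\cL u\approx g\mu,\qquad \int|g|^2\,d\mu\ls\int\sup_rA(\cdot,r)^2\,d\mu\approx J,
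\]
where $\mu$ is the energy measure. By stationarity, $\mu$ is homogeneous up to an error controlled by $Z$. The oscillation of $g$ is square summable over the scales in $L^2(\mu)$. So the energy can grow only on a set whose $\mu$-measure is a small multiple of $J$, and off this set $A$ is controlled linearly. The resulting inequality for $J$ closes, and yields

\begin{lemma}\label{la:decay}
Let $W:=A^2+J$. There are $\eps>0$ and $\Lambda>1$ such that, if $u$ is stationary in $B_{2\Lambda r}(x)$ and $\Theta(x,\Lambda r)\le\eps$, then
\[
W(x,r)\le\tfrac12\sup_{r\le t\le\Lambda r}W(x,t).
\]
\end{lemma}

Several ingredients are borrowed. The use of a frame goes back to H\'elein. Ours is obtained by parallel transport through the scales, as in Tao's gauge for wave maps \cite{Tao}, rather than by minimization as in \cite{S11}. The martingale estimate in Section~\ref{ss:sq} is of the kind used by Tolsa \cite{To}. Deciding the positivity of weighted higher order forms by the Mellin transform is familiar from Maz'ya's work \cite{Ma}. Section~\ref{s:dim} follows Lin's analysis of defect measures \cite{Lin}, see also \cite{AS,Sch,MPS}.

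\medskip\noindent
\emph{Notation.} Constants $c,C>0$, and those hidden in $\ls$, depend only on $n$, $s$, $\cN$, unless a subscript indicates otherwise. We write $\|\cdot\|_{\sigma,\rho}$ for the norm of $H^\sigma(B_\rho)$, the space of restrictions of elements of $H^\sigma(\R^n)$. We set $\dot v(y):=y\cdot\nabla v(y)$. For a convolution kernel $\psi$ we write $\psi_r:=r^{-n}\psi(\cdot/r)$. We fix $\delta_0>0$ and smooth compactly supported maps $\pi$, $\Pi$ on $\R^N$, with $\Pi$ symmetric-matrix valued, such that on $U:=\{\dist(\cdot,\cN)<2\delta_0\}$ the map $\pi$ is the nearest point projection and $\Pi(z)$ is the orthogonal projection onto $T_{\pi(z)}\cN$. We use freely the calculus of pseudodifferential operators and the product and composition estimates in $H^s\cap L^\infty$, see \cite{Tay}.

\section{Preliminaries}\label{s:pre}
\subsection{The Two Variations}
Multiplying the kernel of $\cL$ by a radial cutoff function, we write $\cL=\cL_0+\cL_1$. The operator $\cL_0$ has symbol $|\xi|^{2s}$ modulo $S^{-\infty}$, and its kernel is supported in $B_{1/2}$, or in a smaller ball when this is needed. The kernel of $\cL_1$ is smooth, and its derivatives of order $l$ are $O(|y|^{-n-2s-l})$.

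Outer variations give $\pr{\cL u}{\Pi(u)\varphi}=0$ for $\varphi\in C_0^\infty(D)$. If we mollify a compactly supported $\varphi\in H^s\cap L^\infty$, the products with $\Pi(u)$ converge weakly in $H^s$. Hence
\begin{equation}\label{eq:el}
\pr{\cL u}{\varphi}=0\quad\text{if $\varphi\in H^s\cap L^\infty$ has compact support in $D$ and $\varphi\in T_u\cN$ a.e.}
\end{equation}

For smooth bounded $v$ let $\cS(v,X):=\pr{\cL v}{X\cdot\nabla v}$. The operator $(X\cdot\nabla)^*\cL_0+\cL_0(X\cdot\nabla)$ has order $2s$ and principal symbol
\begin{equation}\label{eq:stress}
|\xi|^{2s-2}\big(2s\,\xi\cdot\nabla X\,\xi-|\xi|^2\dv X\big).
\end{equation}
So $\cS(\cdot,X)$ extends to $L^\infty\cap H^s_{loc}(D)$, and it is continuous along mollifications. The identity $\mathcal E(u\circ\Psi_t|u)=2\int_0^t\cS(u\circ\Psi_{t'},X)\,dt'$ passes to the limit as well. Thus inner variations give
\begin{equation}\label{eq:stat}
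\cS(u,X)=0\quad\text{for all }X\in C_0^\infty(D,\R^n).
\end{equation}

\subsection{Oscillation and Scaled Energies}
Fix $\gamma:=\frac14\min\{s,1\}$, an integer $k\ge s+3$, and then an integer $K$ which is large depending on $n,s,k$. Let $\cT_K$ be the set of $\varphi\in C_0^\infty(B_1)$ with $\|\varphi\|_{C^K}\le1$. Fix a radial $\vartheta\in C_0^\infty(B_1)$ with integral one whose moments of order $1,\dots,k$ vanish. Set $\bar v:=\int\vartheta v$ and $v':=v-\bar v$. With $v=u_{x,r}$ we define
\begin{align*}
a(x,r)&:=\sup\Big\{\Big|\int v\varphi\Big|:\varphi\in\cT_K,\ \int\varphi=0\Big\},&A(x,r)&:=\sup_{t\ge r}(r/t)^\gamma a(x,t),\\
\Theta(x,r)&:=\|v'\|_{s,1}^2+A(x,r)^2,&Z(x,r)&:=\|\dot v\|_{s-1,1}^2,\\
F(x,r)&:=\sup_{\varphi\in\cT_K}|\pr{\cL v}\varphi|,&H(x,r)&:=\sup_{\varphi\in\cT_{K+1}}|\pr{\cL v}{\dot\varphi+m\varphi}|.
\end{align*}
We omit $x$ when it is fixed, and use the same letters for functions other than $u$. Since $\pr{\cL\dot v}\varphi=-\pr{\cL v}{\dot\varphi+m\varphi}$, the quantity $H$ measures how far $\cL v$ is from being homogeneous.

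The following facts are immediate. We have $Z\ls\Theta$, and $A(x,t)\le(t/r)^\gamma A(x,r)$ for $t\ge r$. For $\cN$-valued maps, $A\ls1$. Each of $a,A,\Theta,Z,F$ at scale $r$ is at most $C_\lambda$ times its value at any scale $t\in[r,\lambda r]$. For $\Theta$ the same holds for non-concentric nested balls, and $A(x',r)\le C_\lambda A(x,r)$ if $|x-x'|\le\lambda r$.

Moreover $\|v'\|_{-K-n,4}\ls A(1)$. So by interpolation, norms of $v'$ of order below $s$, and of $\dot v$ of order below $s-1$, are bounded by $\eta$ times the top order norm plus $C_\eta A(1)$. Finally,
\begin{equation}\label{eq:tail}
\Big|\int v'g\Big|\ls A(1)\qquad\text{if }|\nabla^lg|\ls(1+|y|)^{-n-2s-l}\text{ for }l\le K.
\end{equation}
To see this, decompose $g$ dyadically, subtract from each piece the multiple of $\vartheta_{2^j}$ with the same integral, and use $|\int v(\vartheta_{2^j}-\vartheta)|\ls2^{j\gamma}A(1)$. If $g$ vanishes on $B_L$, one gains a factor $L^{\gamma-2s}$. By \eqref{eq:tail}, $\cL v$ is defined for every distribution with $A(1)<\infty$. Also, for $g$ and $X$ supported in $B_1$,
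\begin{equation}\label{eq:Lbound}
|\pr{\cL v}g|\ls\Theta(2)^{1/2}\|g\|_{H^s},\qquad|\cS(v,X)|\le C_X\Theta(2).
\end{equation}

\begin{lemma}[Linear estimate]\label{la:lin}
For $r\le R$,
\[
a(r)\ls\frac rRA(R)+\int_r^R\frac rtF(t)\dl t,\qquad A(r)\ls\Big(\frac rR\Big)^\gamma A(R)+\int_r^R\Big(\frac rt\Big)^\gamma F(t)\dl t.
\]
\end{lemma}
\begin{proof}
We may assume $r=1$ and $R\ge32$. If $\varphi\in\cT_K$ has integral zero, its Riesz potential $g$ solves $\cL g=\varphi$ and satisfies $|\nabla^lg|\ls(1+|y|)^{-m-1-l}$. This holds for $l\le K$, and outside $B_2$ for all $l$. Decompose $g$ dyadically. The piece at scale $t$ contributes $O(t^{-1}F(t))$ to $\int v\varphi$. For $t\ge R/2$ we use instead the bound $O(t^{-1}A(t))$ from \eqref{eq:tail}, which is summable because $\gamma<1$. The second inequality follows from the first.
\end{proof}

\subsection{The Energy Measure}
Let $u_r:=\vartheta_r*u$. Then $r\partial_ru_r=\psi_r*u$, where $\psi:=-\dv(y\vartheta)$ has vanishing moments up to order $k$. Fix a radial $0\le\omega\in C_0^\infty(B_3)$ with $\omega=1$ on $B_2$, and set
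\begin{gather*}
d(y,r)^2:=\sum_{l\le k+n}\omega_r*|r^l\nabla^l\psi_r*u|^2(y),\qquad e(y):=\int_0^\infty r^{-2s}d(y,r)^2\dl r,\\
\mu=\mu_u:=e\,dy,\qquad E(x,r):=r^{-m}\mu(B_r(x))=\mu_{u_{x,r}}(B_1).
\end{gather*}
By Sobolev's inequality,
\begin{equation}\label{eq:d}
\sup_{B_{2r}(y)}|r^l\nabla^l\psi_r*u|\ls d(y,r)\ls A(y,r)\qquad(l\le k).
\end{equation}
We also recall that, since $0<s<k$,
\begin{equation}\label{eq:synth}
\Big\|\int_0^1g_t\dl t\Big\|_{H^s}^2\ls\int_0^1t^{-2s}\sum_{l\le k}\|t^l\nabla^lg_t\|_2^2\dl t .
\end{equation}

\begin{lemma}\label{la:mu}
Let $u\in L^\infty\cap H^s_{loc}(D)$. Then $E(x,r)\ls\Theta(x,2r)$, and $\Theta(x,r)\to0$ as $r\to0$ for $\cH^m$-a.e.\ $x\in D$.
\end{lemma}
\begin{proof}
For the first claim use Plancherel's theorem on the scales below $r/8$, and \eqref{eq:d} on the others. In particular $e\in L^1_{loc}(D)$, so $E(x,r)\to0$ for $\cH^m$-a.e.\ $x$.

Writing $u=u_r-\int_0^r\psi_t*u\,\frac{dt}t$ and using \eqref{eq:synth}, we get $\Theta(x,r)\ls E(x,2r)+A(x,r)^2$. Now pair $\int_0^\infty\psi_t*u\,\frac{dt}t$ with a test function of integral zero on $B_r(x)$. The scales $t\ge r$ gain a factor $r/t$, so
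\[
a(x,r)\ls\sum_{j\ge0}2^{-j}\min\{\|u\|_\infty,E(x,2^jr)^{1/2}\}.
\]
Thus $E(x,r)\to0$ implies $\Theta(x,r)\to0$.
\end{proof}

The quantity $J$ in Lemma~\ref{la:decay} is defined by
\[
A^*(y,R):=\sup_{r\le R}\Big(A(y,r)+\mathbf 1_{\{\dist(u_r(y),\cN)>\delta_0\}}\Big),\qquad J(x,R):=R^{-m}\int_{B_R(x)}A^*(\cdot,R)^2\,d\mu.
\]
Note that $A^*\ls1$, $J\ls E$, and $\dist(u_r(y),\cN)^2\ls\Theta(y,r)$.

\section{Almost Monotonicity: Proof of Lemma~\ref{la:crude}}
\subsection{Division by the Radial Derivative}
Let $\beta(y):=\exp(-2/(1-|y|^2))$ on $B_1$, and $\beta:=0$ elsewhere. Then $\nabla\beta=-2y\zeta^2$, where $\zeta$ and $\sqrt\beta$ are smooth, and positive on $B_1$. Let $\mathcal P^\nu$ be the class of real classical pseudodifferential operators of order $\nu$ which commute with $O(n)$ and whose kernels have compact support in $B_3\times B_3$.

\begin{lemma}\label{la:div}
For every $j$ there are a symmetric $S\in\mathcal P^{2s}$ with principal symbol $\beta|\xi|^{2s}$, an operator $R\in\mathcal P^{2s-2}$ with principal symbol $2s\zeta^2|\xi|^{2s-2}$, and $T\in\mathcal P^{2s-j}$, such that
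\[
S-\beta\cL_0=R\circ(y\cdot\nabla)+T.
\]
\end{lemma}
\begin{proof}
Let $\sigma$ be the principal symbol of an element of $\mathcal P^\nu$. As the operator is real, $\operatorname{Im}\sigma$ is odd in $\xi$. If $y\cdot\xi=0$, some reflection fixes $y$ and reverses $\xi$, so $\operatorname{Im}\sigma(y,\xi)=0$. The gradient of $y\cdot\xi$ does not vanish for $\xi\ne0$. Hence $\operatorname{Im}\sigma=(y\cdot\xi)\rho$, where $\rho$ is smooth, invariant, even in $\xi$ and homogeneous of degree $\nu-1$. So, modulo $\mathcal P^{\nu-1}$, the operator is the sum of a symmetric element of $\mathcal P^\nu$ and an element of $\mathcal P^{\nu-1}\circ(y\cdot\nabla)$.

Apply this repeatedly to $\frac12(\beta\cL_0+\cL_0\beta)-\beta\cL_0=\frac12[\cL_0,\beta]$, whose principal symbol is $2s\zeta^2|\xi|^{2s-2}\,iy\cdot\xi$.
\end{proof}

Fix $j$ large compared with $K$, and define
\[
\cM(v):=\pr{Sv'}{v'},\qquad F_0(v):=\pr{\cL v}\beta .
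\]
For smooth $v$, and $w:=\dot v$, let $q(v):=2\pr{Sv'}{w'}-2\cS(v,\beta y)$. Then
\begin{equation}\label{eq:deriv}
\rho\partial_\rho\,\cM(v_{0,\rho})=q(v_{0,\rho})+2\cS(v_{0,\rho},\beta y).
\end{equation}
We have $\cS(v,\beta y)=\pr{\beta\cL v'}{w'}+\bar w\cdot F_0$ and $|\bar w|+|F_0|\ls A(1)$. So Lemma~\ref{la:div} and \eqref{eq:tail} give
\begin{equation}\label{eq:q}
q(v)=2\pr{Rw'}{w'}-2\bar w\cdot F_0+O\big(A(1)\|w'\|_{s-2,4}\big).
\end{equation}
In particular $q$ is a quadratic form with
\begin{equation}\label{eq:qbd}
|q(v)|\ls[v]^2,\qquad[v]:=Z(4)^{1/2}+A(1).
\end{equation}
Thus the integrated form of \eqref{eq:deriv} extends to $L^\infty\cap H^s_{loc}$. We write $\cM(\rho)$, $q(\rho)$, $F_0(\rho)$ for the values at $u_{x,\rho}$. If $u$ is stationary in $B_{8R}(x)$, then
\begin{equation}\label{eq:mono}
\cM(R)-\cM(r)=\int_r^Rq(\rho)\dl\rho .
\end{equation}

Up to operators of one order less, $S=\sqrt\beta(1-\Delta)^s\sqrt\beta$ and $R=2s\zeta(1-\Delta)^{s-1}\zeta$. Therefore, for every $\eta>0$,
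\begin{gather}
c\,\Theta(\tfrac12)-\eta\Theta(4)-C_\eta A(1)^2\le\cM(v)\le C\Theta(4),\label{eq:M}\\
q(v)\ge c\|w'\|_{s-1,1/2}^2-2\bar w\cdot F_0-C[v]\,\|w'\|_{s-2,4}.\label{eq:gard}
\end{gather}

\begin{proof}[Proof of Lemma~\ref{la:crude}]
The claim is trivial for $r\ge R/8$. By \eqref{eq:gard} and interpolation,
\[
q(\rho)\ge cZ(\rho/2)-\eta Z(4\rho)-C_\eta A(\rho)^2 .
\]
Integrating over $[2r,R/4]$ with $\eta$ small, we find
\[
\cM(2r)+c\int_r^RZ\dl t\le C\Theta(R)+C\int_r^RA^2\dl t .
\]
By \eqref{eq:M} we may replace $\cM(2r)$ by $c\Theta(r)-\eta\Theta(8r)$. Apply this at all radii in $[r,R/8]$, take the supremum, and absorb the term containing $\eta$.
\end{proof}

\subsection{The Sign of the Error}
\begin{lemma}\label{la:sign}
There is $c>0$, and for each $\eta>0$ there are $L\ge1$ and $C_\eta$, such that
\[
q(v)\ge c\big(Z(\tfrac12)+|F_0|^2\big)-\eta[v]^2-C_\eta H(L)^2 .
\]
\end{lemma}
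\begin{proof}
The function $\cL\beta$ is radial with integral zero. So $\cL\beta=\dv(yg)$ for a smooth radial $g$ which decays as in \eqref{eq:tail}, and $F_0(v)=-\int\dot v\,g$. Since $2s<n$, the Fourier transform shows that $\cL\log|y|$ is a negative multiple of $|y|^{-2s}$. Taking $v=\log|y|$ we see that $c_0:=\int g>0$.

By \eqref{eq:gard} it suffices to find, for each $\eta$, constants with
\begin{equation}\label{eq:ehr}
\|w'\|_{s-2,4}+|F_0+c_0\bar w|\le\eta[v]+C_\eta H(L).
\end{equation}
Suppose there are none. Then there are $v_i$ with $\bar v_i=0$, $[v_i]=1$ and $\cL\dot v_i\to0$ as distributions on $\R^n$, for which the left-hand side exceeds $\eta$. A subsequence converges to a distribution $h$ with $A(1)\le1$. By \eqref{eq:tail}, $\cL\dot h=0$ and $F_0(v_i)\to F_0(h)$.

Apply the first inequality of Lemma~\ref{la:lin} to $\dot h$, with $K+1$ in place of $K$, and let $R\to\infty$. It follows that $\dot h$ is constant, and so $F_0(h)=-c_0\dot h$. By Rellich's theorem $\dot v_i\to\dot h$ in $H^{s-2}(B_4)$. So the left-hand side of \eqref{eq:ehr} tends to zero, a contradiction.
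\end{proof}

\begin{lemma}[Dilations of the energy measure]\label{la:muhom}
If $v$ is stationary in $B_8$ and $\varphi\in\cT_{K+1}$, then
\[
\Big|\int(\dot\varphi+m\varphi)\,d\mu_v\Big|\ls\Theta(4)^{1/2}[v].
\]
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the symmetric bilinear form with $\mathcal B(v,v)=\int\varphi\,d\mu_v$. By scaling, smooth functions satisfy $\int(\dot\varphi+m\varphi)\,d\mu_v=-2\mathcal B(v,\dot v)$. The scales $r\ge\frac14$ contribute $O(A(1)^2)$ to $\mathcal B(v,\dot v)$. The other scales contribute $\pr{Bv'}{\dot v}$, where
\[
B=\sum_{l\le k+n}\int_0^{1/4}r^{2l-2s}\,(\nabla^l\psi_r*)^*\,(\omega_r*\varphi)\,(\nabla^l\psi_r*)\dl r .
\]
As $\hat\psi$ is radial and vanishes to order $k$ at $0$, the symbol of $B$ equals $c_1\varphi|\xi|^{2s}$ modulo $S^{2s-1}_{1,0}$ for a constant $c_1$. Its kernel is supported in $B_2\times B_2$. Hence $B-c_1\varphi\cL_0$ maps $H^s$ to $H^{1-s}$, uniformly in $\varphi$ if $K$ is large. Using \eqref{eq:tail} for $\cL_1$, we obtain
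\[
\Big|\int(\dot\varphi+m\varphi)\,d\mu_v+2c_1\cS(v,\varphi y)\Big|\ls\Theta(4)^{1/2}[v].
\]
This inequality extends by mollification, and we conclude by \eqref{eq:stat}.
\end{proof}

\section{A Frame Transported through the Scales}\label{s:frame}
In this section $u$ is stationary in $B_{16}$, and $A^*:=A^*(\cdot,1)$.

\subsection{Construction and Lower Order Products}
For $0<r\le1$ let $\Pi_r:=\Pi(u_r)$. At each point of $\R^n$ solve
\[
\partial_rP_r=[\partial_r\Pi_r,\Pi_r]\,P_r,\quad P_1=I,\qquad\text{and set }V_r:=\Pi_rP_r .
\]
The commutator is antisymmetric, so $P_r$ is orthogonal. Differentiate the equation in space and use Duhamel's formula, whose propagator is again orthogonal. By \eqref{eq:d} and induction on $l$, we get $|\nabla^lP_r|\ls\int_r^1t^{-l}A(y,t)\frac{dt}t$ on $B_{2r}(y)$. Thus
\begin{equation}\label{eq:P}
\sup_{B_{2r}(y)}r^l\big(|\nabla^lu_r|+|\nabla^lP_r|+|\nabla^lV_r|\big)\ls A(y,r)\qquad(1\le l\le k).
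\end{equation}

Both $r\partial_rV_r$ and $r\partial_r\pi(u_r)$ have the form $\Gamma(u_r,P_r)[\psi_r*u]$, with $\Gamma$ smooth and linear in the last argument. Call the two coefficients $\Gamma^V$ and $\Gamma^\pi$. On $U$ we have $\Pi\,d\Pi\,\Pi=0$, so that $\Gamma^V[\xi]=(I-\Pi)\,d\Pi[\xi]\,P$, while $\Gamma^\pi=d\pi$. Consequently
\begin{equation}\label{eq:orth}
\Pi\,\Gamma^V=0,\qquad(I-\Pi)\,\Gamma^\pi=0\qquad\text{on }U.
\end{equation}
By \eqref{eq:d}, \eqref{eq:synth} and \eqref{eq:P}, $V_r$ converges in $H^s_{loc}(B_{16})$ to a bounded map $V$ as $r\to0$, and
\begin{equation}\label{eq:VV}
\fint_{B_{2r}(x)}|V-V_r|\ls E(x,2r)^{1/2}.
\end{equation}
The columns of $V$ lie in $T_u\cN$, because $\Pi_r\to\Pi(u)$ a.e.

With $\kappa(r,t):=\min\{(r/t)^\gamma,(r/t)^{k-2}\}$ we introduce a linear and a quadratic majorant,
\begin{align*}
\cD_\rho(y,r)&:=\int_0^\rho\kappa(r,t)\fint_{B_r(y)}d(\cdot,t)\dl t,\\
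\cQ(y,r)&:=\int_0^1\kappa(r,t)\fint_{B_r(y)}A^*\,d(\cdot,t)\dl t+r^kA(y,1).
\end{align*}
Since $\gamma<s<k-2$, Young's inequality gives
\begin{equation}\label{eq:schur}
\int_0^\rho\!\!\int_{B_{2\rho}(x)}r^{-2s}\cD_\rho^2\,dy\dl r\ls\mu(B_{3\rho}(x)),\qquad\int_0^1\!\!\int_{B_3}r^{-2s}\cQ^2\,dy\dl r\ls W(0,4).
\end{equation}

\begin{lemma}\label{la:prod}
For $y\in B_3$ and $r\le1$,
\begin{equation}\label{eq:prod1}
|(\psi_r*V)^T(\psi_r*u)|(y)\ls d(y,r)\,\cQ(y,r).
\end{equation}
If moreover $r\le\rho\le1$ and $|\nabla^l\phi|\le\rho^{-l}$ for $l\le k$, then $\Xi:=\psi_r*\big((\phi-\phi(y))(V-V_\rho)\big)(y)$ satisfies
\begin{equation}\label{eq:prod2}
|\Xi^T(\psi_r*u)(y)|\ls\frac r\rho\,(d+\cD_\rho)\,\cQ\,(y,r).
\end{equation}
\end{lemma}
\begin{proof}
Write $\Gamma_t:=\Gamma(u_t,P_t)$ and $\Gamma_0:=\Gamma_r(y)$. Let $\theta$ satisfy $|\nabla^l\theta|\le\max\{r,t\}^{-l}$ on $B_r(y)$ for $0\le l\le k$. We claim that
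\begin{equation}\label{eq:freeze}
\big|\psi_r*\big(\theta\,(\Gamma_t-\Gamma_0)[\psi_t*u]\big)(y)\big|\ls\min\Big\{1,\frac{r^k}{t^k}\Big\}\Big(1+\Big|\log\frac rt\Big|\Big)\fint_{B_r(y)}A^*d(\cdot,t).
\end{equation}
For $t\le r$ this follows from $|\Gamma_t(z)-\Gamma_0|\ls(1+\log\frac rt)A^*(z)$, $z\in B_r(y)$, which is a consequence of \eqref{eq:d} and \eqref{eq:P}. For $t\ge r$ we use the moment condition $|\psi_r*h(y)|\ls r^k\sup_{B_r(y)}|\nabla^kh|$. By \eqref{eq:d} and \eqref{eq:P}, the supremum is at most $Ct^{-k}(1+\log\frac tr)A^*(z)d(z,t)$ for every $z\in B_r(y)$, and we average over $z$. In the same way, if $\Gamma_t-\Gamma_0$ is replaced by $\Gamma_t$ or by a constant, \eqref{eq:freeze} holds without $A^*$ and the logarithm. We call this the linear bound.

Take $\theta=1$ and integrate over $t\in(0,1)$. The convolutions of $\psi_r$ with $u_1$, $\pi(u_1)$ and $V_1$ are $O(r^kA(y,1))$. Since $u=\pi(u)$, we obtain at $y$
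\[
\psi_r*V=\Gamma^V_0[\psi_r*u]+O(\cQ),\qquad\psi_r*u=\Gamma_0^\pi[\psi_r*u]+O(\cQ).
\]
In particular $|\psi_r*V|\ls d+\cQ$. Next take $\theta=\frac{\rho}{\max\{r,t\}}(\phi-\phi(y))$ and integrate over $t\in(0,\rho)$. The linear bound gives $|\Xi|\ls\frac r\rho\cD_\rho$. If $u_r(y)\in U$, then \eqref{eq:freeze} and \eqref{eq:orth} give
\begin{equation}\label{eq:quad}
|\Pi_r\,\psi_r*V|+|(I-\Pi_r)\,\psi_r*u|+\frac\rho r|\Pi_r\Xi|\ls\cQ .
\end{equation}
If $u_r(y)\notin U$, then $A^*\ge c$ on all of $B_r(y)$, by \eqref{eq:P} and the definition of $A^*$. In this case \eqref{eq:quad} follows from the linear bound.

Now use $M^T\xi=(\Pi_rM)^T\xi+M^T(I-\Pi_r)\xi$ with $\xi=\psi_r*u$. For $M=\Xi$ this gives \eqref{eq:prod2}. For $M=\psi_r*V$ it gives the bound $\cQ d+(d+\cQ)\min\{d,\cQ\}\le3d\cQ$.
\end{proof}

On $B_3$ define the vector field $g$ by
\[
g\,e=\int_0^1r^{-2s}(\psi_r*V)^T(\psi_r*u)\dl r ,
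\]
and let $g:=0$ elsewhere. By \eqref{eq:prod1}, the Cauchy--Schwarz inequality and \eqref{eq:schur},
\begin{equation}\label{eq:g}
\int|g|^2\,d\mu\ls W(0,4).
\end{equation}

\subsection{A Square Function}\label{ss:sq}
Fix $3^n$ shifted dyadic grids such that every ball of radius $\rho$ lies in a cube of one of them with side length $\ell(Q)\le12\rho$. With respect to the restriction of $\mu$ to $B_3$, let $g_Q$ be the averages of $g$, let $\Delta_Qg$ be its martingale differences, and let $g^*(x):=\sup_{Q\ni x}|g_Q|$. Denote the center of $Q$ by $x_Q$. Define a measure on $\R^n\times(0,\infty)$ by
\[
\lambda:=\mathbf 1_{B_3\times(0,1)}\,r^{-2s}\big(\cQ^2+(A^*d)^2\big)\,dy\,\frac{dr}r+\sum_Q\|\Delta_Qg\|_{L^2(\mu)}^2\,\delta_{(x_Q,\ell(Q))}.
\]
By orthogonality, \eqref{eq:schur} and \eqref{eq:g}, its mass is $O(W(0,4))$. Set
\[
Y(x,\rho)^2:=\rho^{-m}\int_{B_\rho(x)\times(0,\rho)}\Big(\frac r\rho\Big)^\gamma d\lambda(y,r),\qquad G(x)^2:=g^*(x)^2+\int_0^1\frac{Y(x,\rho)^2}{E(x,\rho)}\dl\rho .
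\]

\begin{lemma}\label{la:G}
$\int_{B_1}G^2\,d\mu\ls W(0,4)$.
\end{lemma}
\begin{proof}
For $g^*$ this is Doob's inequality. Covering $B_\rho(y)$ by boundedly many sets of diameter less than $\rho$ shows that $\int_{B_\rho(y)\cap B_1}\mu(B_\rho(x))^{-1}d\mu(x)\ls1$. By Fubini's theorem the second term is therefore controlled by the mass of $\lambda$.
\end{proof}

\subsection{The Right-Hand Side as a Multiple of the Energy Measure}
\begin{lemma}\label{la:rep}
For each $\eta>0$ there are $L\ge8$ and $\eps>0$ with the following property. Let $x\in B_1$, $L\rho\le1$, and $\Theta(x,t)\le\eps$ for $\rho\le t\le4$. Then there is $b\in\R^N$ with
\[
|b|\ls G(x),\qquad|b|^2E(x,\rho)\ls\rho^{-m}W(0,4),
\]
such that $v:=u_{x,\rho}$ satisfies
\[
\Big|\pr{\cL v}\varphi-b\int\varphi\,d\mu_v\Big|\le\eta\big(A(x,\rho)+Y(x,L\rho)\big)\qquad\text{for all }\varphi\in\cT_K .
\]
\end{lemma}
\begin{proof}
Write $A=A(x,\rho)$, $Y=Y(x,L\rho)$ and $\phi:=\varphi((\cdot-x)/\rho)$. We take $L\ge24\sqrt n$, and $\eps$ so small that $u_\rho(x)\in U$.

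\underline{The tangential part.} By \eqref{eq:el}, $\pr{\cL u}{\phi V}=0$, column by column. By \eqref{eq:Lbound} and \eqref{eq:P},
\[
\pr{\cL u}{\phi V_\rho}=V_\rho(x)^T\pr{\cL u}\phi+O(\rho^m\sqrt\eps A).
\]
For the rest we use Calder\'on's formula: with a constant $c_\psi>0$,
\[
\pr{\cL u}{\phi(V-V_\rho)}=c_\psi\int_0^\infty r^{-2s}\int\big(\psi_r*(\phi(V-V_\rho))\big)^T(\psi_r*u)\,dy\dl r .
\]
For $r\ge\rho$ we have $|\psi_r*u|\ls(r/\rho)^\gamma A$ on $B_{2r}(x)$. So by \eqref{eq:VV} these scales contribute $O(\rho^m\sqrt\eps A)$. For $r\le\rho$ we write
\[
\psi_r*(\phi(V-V_\rho))=\phi\,\psi_r*V-\phi\,\psi_r*V_\rho+\Xi .
\]
Since $|\psi_r*V_\rho|\ls(r/\rho)^kA$, the second term contributes $O(\rho^m\sqrt\eps A)$. By \eqref{eq:prod2} and \eqref{eq:schur}, the third contributes $O(\rho^m\sqrt\eps\,Y(x,2\rho))$. The first gives $c_\psi\int\phi g\,d\mu$, except that the scales $\rho\le r\le1$ are missing. On these scales $|\psi_r*V|\ls\sqrt\eps$ in $B_\rho(x)$, by \eqref{eq:P} and \eqref{eq:VV}. So adding them costs $O(\rho^m\sqrt\eps A)$.

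Let $Q\supset B_\rho(x)$ be a dyadic cube with $\ell(Q)\le12\rho$. As martingale differences have mean zero,
\[
\Big|\int\phi\,(g-g_Q)\,d\mu\Big|\ls\sum_{Q'\subset Q}\frac{\ell(Q')}\rho\,\mu(Q')^{1/2}\|\Delta_{Q'}g\|_{L^2(\mu)}\le C_L\,\rho^m\sqrt\eps\,Y .
\]
The vector $b:=-c_\psi P_\rho(x)g_Q$ satisfies the two stated bounds, by \eqref{eq:g}. Since $P_\rho V_\rho^T=\Pi_\rho$, we have shown that
\[
\Big|\Pi_\rho(x)\pr{\cL v}\varphi-b\int\varphi\,d\mu_v\Big|\le C_L\sqrt\eps\,(A+Y).
\]

\underline{The normal part.} Let $p:=\pi(\bar v)$, so that $\Pi_\rho(x)=\Pi(p)$. As $v$ takes values in $\cN$,
\[
|(I-\Pi(p))(v-p)|\ls|v-p|^2\le4|v'|^2 .
\]
Averaging gives $|\bar v-p|\ls\int_{B_1}|v'|^2$. Split $\cL\varphi$ by a cutoff function supported in $B_L$, and apply \eqref{eq:tail} to the outer part. This yields
\[
|(I-\Pi(p))\pr{\cL v}\varphi|\ls L^{\gamma-2s}A+\int_{B_L}|v'|^2 .
\]
For $\delta\in(0,1)$ we have $|v'|\le C_{L,\delta}A+C\int_0^\delta d_v(\cdot,t)\frac{dt}t$ on $B_L$, where $d_v$ is formed with $v$ in place of $u$. By H\"older's inequality and $d^4\ls(A^*d)^2$,
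\[
\int_{B_L}|v'|^2\le C_{L,\delta}A^2+C_L\delta^{s/2}\Big(\int_0^\delta t^{-s}\int_{B_L}d_v^4\dl t\Big)^{1/2}\le C_{L,\delta}\sqrt\eps A+C_L\delta^{s/2}Y .
\]
Choose $L$, then $\delta$, and then $\eps$.
\end{proof}

\section{The Decay Estimate: Proof of Lemma~\ref{la:decay}}
\begin{proposition}\label{pr:point}
For each $\eta\in(0,1)$ there are $\eps>0$ and $C_\eta$ such that, if $u$ is stationary in $B_{16}$ and $\Theta(0,8)\le\eps$, then
\[
A^*(x,1)\le C_\eta A(0,1)+\eta\,G(x)\qquad\text{for $\mu$-a.e.\ }x\in B_1 .
\]
\end{proposition}
\begin{proof}
We have $A^*\le C_0$ for a fixed constant $C_0$. So we may assume $G:=G(x)\le G_0:=1+C_0/\eta$. We omit $x$ from the notation.

Let $\eta_1,\eta_2,\eta_3\in(0,1)$ be small numbers, chosen below. Let $L_1$ correspond to $\eta_1$ in Lemma~\ref{la:sign}, and let $L_2,\eps_2$ correspond to $\eta_2$ in Lemma~\ref{la:rep}. Set
\[
\rho_0:=(16L_1L_2)^{-1},\qquad\eps_1:=\min\{\eps_2,\eta_2^2G_0^{-2}\}.
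\]
Constants $C_*$ may depend on all these numbers, but not on $\eps$. On $[\rho_0/2,4]$ we have $\Theta\le C_*\eps$. Suppose that $r<\rho_0$ and
\begin{equation}\label{eq:boot}
\Theta(t)\le\eps_1\qquad\text{for }r\le t\le4 .
\end{equation}
We shall extend this bound to $[r/2,4]$.

By the definition of $G$ and Lemma~\ref{la:mu},
\[
\sup_{r\le t\le1/2}Y(t)^2+\int_r^1Y^2\dl t\ls\eps_1G^2 .
\]
For $r\le\rho\le2L_1\rho_0$ let $\mathrm{err}(\rho):=\eta_2(A(\rho)+Y(L_2\rho))$. Lemma~\ref{la:rep} has three consequences:
\begin{align}
F(\rho)&\ls\eps_1G+\mathrm{err}(\rho),\label{eq:c1}\\
F(\rho/2)&\ls|F_0(\rho)|+\mathrm{err}(\rho),\label{eq:c2}\\
H(\rho)&\ls\eta_2Z(4\rho)^{1/2}+\mathrm{err}(\rho).\label{eq:c3}
\end{align}
For \eqref{eq:c2} we used that $\mu\ge0$ and $\beta\ge c$ on $B_{1/2}$. For \eqref{eq:c3} we used Lemma~\ref{la:muhom} and $G\sqrt{\eps_1}\le\eta_2$.

Insert \eqref{eq:c1} and \eqref{eq:c2} into Lemma~\ref{la:lin} with $R=\rho_0$. For small $\eta_2$ the terms containing $A$ can be absorbed, and we get
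\begin{gather}
\sup_{r\le\rho\le1}A(\rho)\le C_*A(1)+C\eta_2\sqrt{\eps_1}\,G,\label{eq:supA}\\
\int_r^1A^2\dl\rho\le C_*\eps+C\int_{2r}^{2\rho_0}|F_0|^2\dl\rho+C\eta_2^2\eps_1G_0^2 .\label{eq:intA}
\end{gather}
Let $I:=\int_r^1(Z+A^2)\frac{d\rho}\rho$. Integrate Lemma~\ref{la:sign} over $[2r,2\rho_0]$, and use \eqref{eq:mono}, \eqref{eq:c3} and \eqref{eq:intA}. The result is
\[
\cM(2r)+cI\le C_*\eps+C\eta_1I+C_{\eta_1}\eta_2^2\,(I+\eps_1G_0^2).
\]
Fix $\eta_1$ with $C\eta_1\le c/4$, and require $C_{\eta_1}\eta_2^2\le c/4$. By \eqref{eq:M}, \eqref{eq:boot} and \eqref{eq:supA},
\[
-\cM(2r)\le\eta_3\eps_1+C_*\eps+C_{\eta_3}\eta_2^2\eps_1G_0^2 .
\]
This bounds $I$, and Lemma~\ref{la:crude} gives
\[
\Theta(r)\le C_*\eps+\big(C\eta_3+C_{\eta_3}\eta_2^2G_0^2\big)\eps_1 .
\]
Let $C_1$ be such that $\Theta(t)\le C_1\Theta(r)$ for $t\in[r/2,r]$. Choose $\eta_3$, then $\eta_2$, and finally $\eps$, so that the right-hand side above is at most $\eps_1/C_1$. Then \eqref{eq:boot} extends to $[r/2,4]$.

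By induction, \eqref{eq:boot} and \eqref{eq:supA} hold for all $r>0$. If $\eta_2$ was chosen small enough, \eqref{eq:boot} implies $\dist(u_r(x),\cN)\le\delta_0$ for all $r\le1$, and \eqref{eq:supA} is the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{la:decay}]
First let $u$ be stationary in $B_{16}$ with $\Theta(0,8)\le\eps$. By Proposition~\ref{pr:point} and Lemma~\ref{la:G},
\[
J(0,1)\ls(C_\eta^2\eps+\eta^2)\,W(0,4).
\]
So $J(0,1)\le\frac14W(0,4)$ if $\eps$ is small.

Next apply Lemma~\ref{la:rep} with $x=0$ and $\rho=1/L$. For small $\eps$ it gives
\[
F(0,1/L)\ls(\eta+C_L\sqrt\eps)\sup_{1/L\le t\le4}W(0,t)^{1/2}.
\]
By Lemma~\ref{la:lin}, $A(0,\theta/L)\le C\theta^\gamma A(0,1/L)+C_\theta F(0,1/L)$ for $\theta\in(0,1)$. Choosing $\theta$, then $\eta$, and then $\eps$, we get $A(0,\theta/L)^2\le\frac14\sup_{1/L\le t\le4}W(0,t)$.

Rescale these two estimates separately, so that both left-hand sides are evaluated at $(x,r)$. The lemma follows with $\Lambda:=8L/\theta$ and a smaller $\eps$.
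\end{proof}

\section{Regularity Estimates: Proof of Theorem~\ref{th:reg}}
We show that there is $\eps_0>0$ with the following property:
\begin{equation}\label{eq:epsreg}
\text{if $u$ is stationary in $B_{2r}(x)$ and $\Theta(x,r)\le\eps_0$, then $u$ is smooth in $B_{r/2}(x)$,}
\end{equation}
with uniform bounds for $u_{x,r}$. Together with Lemma~\ref{la:mu} this gives $\cH^m(\sing u)=0$. It also gives the first claim of the theorem, because there $\Theta(x,r)\le C_r\eps^2+Cr^{2\gamma}$ for $x\in B_{1/2}$ and $r\le\frac18$.

\subsection{H\"older Continuity}
Let $u$ be stationary in $B_4(x)$ with $\Theta(x,2)\le\eps'$, and let $\eps,\Lambda$ be as in Lemma~\ref{la:decay}. Suppose that $\Theta(x,\cdot)\le\eps$ on $[r_0,1]$. Then $\overline W(r):=\sup_{r_0\le t\le r}W(x,t)$ satisfies $\overline W(r)\le\frac12\overline W(\Lambda r)$ for $r_0\le r\le1/\Lambda$. Also $W\ls\eps'$ on $[1/\Lambda,1]$. Hence, for a fixed $\alpha\in(0,\gamma]$,
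\begin{equation}\label{eq:Adecay}
A(x,r)^2\ls\eps'r^{2\alpha}\qquad(r_0\le r\le1).
\end{equation}
Lemma~\ref{la:crude} now gives $\Theta(x,\cdot)\ls\eps'$ on $[r_0/2,1]$. So if $\eps'$ is small, \eqref{eq:Adecay} holds for all $r\le1$. Since $|r\partial_ru_r|+r|\nabla u_r|\ls A(\cdot,r)$, it follows that in the situation of \eqref{eq:epsreg} the map $u$ is locally $C^\alpha$ in $B_r(x)$.

\subsection{Smoothness}
We first show that the energy decays. Let $v=u_{x,r}$ with $r$ small, and $p=u(x)$. The map $f(z):=(I-\Pi(z))(\pi(z)-p)$ vanishes to second order at $p$, so $\|f(v)\|_{s,2}\ls r^\alpha\|v-p\|_{s,4}$. By \eqref{eq:el},
\[
\pr{\cL v}{\beta(v-p)}=\pr{\cL v}{\beta f(v)} .
\]
Estimate the left-hand side from below as in \eqref{eq:M}, and the right-hand side by \eqref{eq:Lbound}. We get $\Theta(x,r/2)\le(\eta+Cr^\alpha)\Theta(x,4r)+C_\eta r^{2\alpha}$, and by iteration $\Theta(x,r)\ls r^{2\alpha}$.

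Now let $t\ge s$ and assume $u\in H^t_{loc}$ in the region where this decay holds. We show that $u\in H^{t+\alpha/2}_{loc}$ there. Let $\chi$ be a cutoff function equal to one on a ball $O$. Set $v:=\chi(u-p)$ and $\sigma:=d\pi(p+v)$. Let $\Delta_i$ be the Littlewood--Paley projections and $T$ Bony's paraproduct. We use the following facts \cite{Bo,BCD}, valid for $v\in H^t\cap C^\alpha$ and $\alpha<\min\{1,2s\}$:
\begin{equation}\label{eq:bony}
\pi(p+v)-p-T_\sigma v\in H^{t+\alpha},\qquad[T_\sigma,\cL]v\in H^{t+\alpha-2s},\qquad T_{\cL v}\sigma\in H^{t+\alpha-2s}.
\end{equation}

It remains to treat the resonant part $\mathcal R=\sum_{|i-i'|\le1}\Delta_{i'}\sigma\,\Delta_i\cL v$ of the product $\sigma\cL v$. Split $v-v(y)$ by a cutoff function at scale $2^{-j}$ around $y$. Using the decay of $\Theta$ for the inner part and the H\"older bound for the outer part, we find
\[
\sum_{i\ge j-4}2^{-2si}\fint_{B_{2^{-j}}(y)}|\Delta_i\cL v|^2\le C_\chi2^{2j(s-\alpha)} .
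\]
Apply the Cauchy--Schwarz inequality under the convolution which defines $\Delta_j\mathcal R$. For large $j$ this gives
\[
\|\Delta_j\mathcal R\|_2\le C_\chi2^{j(s-\alpha)}\Big(\sum_{i\ge j-5}2^{2si}\|\Delta_i\sigma\|_2^2\Big)^{1/2}\le C_{\chi,t}\,2^{j(2s-t-\alpha)}\|v\|_{H^t}.
\]
So $\mathcal R\in H^{t+\alpha/2-2s}$.

In $O$ we have $\pi(p+v)-p=v$, and by \eqref{eq:el} also $\sigma\cL v=-\Pi(u)\cL((1-\chi)(u-p))\in H^t_{loc}(O)$. Since $\cL$ is pseudolocal, \eqref{eq:bony} shows that
\[
\cL v\equiv\cL T_\sigma v\equiv T_\sigma\cL v\equiv\sigma\cL v\equiv0\quad\text{modulo }H_{loc}^{t+\alpha/2-2s}(O).
\]
Hence $u\in H_{loc}^{t+\alpha/2}(O)$. All estimates are uniform, and \eqref{eq:epsreg} follows by induction on $t$. \qed

\section{Tangent Maps: Proof of Theorem~\ref{th:dich}}
\subsection{The Phase and the Spirals}
Let $Y_\ell$ be a spherical harmonic of degree $\ell$, extended with degree zero. The formula for the Fourier transform of homogeneous distributions \cite[Chapter IV]{SW} gives
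\begin{equation}\label{eq:mellin}
\cL(|y|^{i\tau}Y_\ell)=P_\ell(\tau)|y|^{i\tau-2s}Y_\ell,\qquad P_\ell(\tau)=4^s\,\frac{\Gamma(\frac{\ell+2s-i\tau}2)\,\Gamma(\frac{\ell+n+i\tau}2)}{\Gamma(\frac{\ell-i\tau}2)\,\Gamma(\frac{\ell+m+i\tau}2)} .
\end{equation}
The argument of $P_\ell$ is a second difference of $a\mapsto\arg\Gamma(\frac{a+i\tau}2)$, with steps $2s$ and $m$. The second derivative of this function is $\operatorname{Im}\sum_j(a+2j+i\tau)^{-2}$. Therefore $P_\ell=|P_\ell|e^{-i\Phi_\ell}$ for $\tau>0$.

From \eqref{eq:phase} and Stirling's formula we read off, for fixed $\ell$: $\Phi_\ell>0$; as $\tau\to\infty$, $\Phi_\ell\approx\tau^{-1}$ and $|P_\ell|\approx\tau^{2s}$; as $\tau\to0$, $\Phi_\ell\approx\tau$ and $|P_\ell|\approx1$ for $\ell\ge1$, while $\Phi_0\to\frac\pi2$ and $|P_0|\approx\tau$.

\underline{Proof of (iii).} If $2s\le4$, the intervals $(2j,2j+2s)$ cover $(0,\infty)$ at most twice. So
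\[
\Phi_\ell(\tau)\le2\int_0^m\frac{\tau\,db}{(\ell+b)^2+\tau^2}<\pi .
\]
The case $m\le4$ is symmetric. If we let $m\to\infty$ and then $\tau\to\infty$, then $\Phi_0(\tau)\to s\pi/2$. So \eqref{P} fails for $s>2$ and large $n$. For $s=3$ and $n=31$,
\[
\Phi_0(7)=\tfrac\pi2+\arctan\tfrac72+\arctan\tfrac74-\arctan\tfrac7{25}-\arctan\tfrac7{27}-\arctan\tfrac7{29}>3.15 ,
\]
and $\Phi_0$ increases with $n$.

\underline{Proof of (ii).} If \eqref{P} fails, then by continuity $\Phi_\ell(\tau)=\pi$ for some $\ell$ and $\tau$. Let the components of $Y$ be an orthonormal basis of the spherical harmonics of degree $\ell$, scaled so that $|Y|\equiv1$. The map $u:=|x|^{i\tau}Y$ lies in $H^s_{loc}$, because $2s<n$. By \eqref{eq:mellin}, $\cL u=-c|x|^{-2s}u$ with $c>0$. If $|v|=1$, then $-2u\cdot(v-u)=|v-u|^2$. Hence
\[
\mathcal E(v|u)=c\int|x|^{-2s}|v-u|^2+\|(-\Delta)^{\frac s2}(v-u)\|_2^2\ge0 .
\]
The tangent maps of $u$ at $0$ are the maps $e^{i\theta}u$.

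\subsection{Homogeneity}
We prove (i), with $x=0$. Constants $C_u$ may depend on $\Theta(8)$.

Let first $v\in C_0^\infty(\R^n\setminus\{0\})$. Let $v_\ell(t)$ be its component of degree $\ell$ on the sphere $|y|=e^t$. Integrate \eqref{eq:deriv} over $(0,\infty)$. The boundary terms vanish, and $\int_0^\infty\rho^{-m}\beta(y/\rho)\frac{d\rho}\rho=c|y|^{-m}$. So \eqref{eq:mellin} and Plancherel's theorem in $t$ give
\[
\int_0^\infty q(v_{0,\rho})\dl\rho=-2c\,\cS(v,|y|^{-m}y)=c'\sum_\ell\int_0^\infty\tau|P_\ell|\sin\Phi_\ell\,\|\hat v_\ell(\tau)\|^2\,d\tau .
\]
By \eqref{P} and the asymptotics above, for each $\ell$
\begin{equation}\label{eq:pos}
\int_0^\infty q(v_{0,\rho})\dl\rho\ge c_\ell\,\|\partial_tv_\ell\|^2_{H^{s-1}(\R)} .
\end{equation}
By approximation, this holds for every bounded $v\in H^s$ with compact support in $\R^n\setminus\{0\}$.

Let $\chi\in C_0^\infty(B_1)$ be radial and equal to one on $B_{1/2}$. For $r<\frac14$ take $v:=(\chi-\chi(\cdot/r))u$. Set
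\[
N_r^2:=1+Z(4r)+\|u_{0,r}\|_{s-1,1}^2\le Z(4r)+\eta\Theta(r)+C_\eta ,
\]
and $\gamma':=\min\{\gamma,m/2\}$. By scaling, the seminorm in \eqref{eq:qbd} satisfies
\begin{align*}
[v_{0,\rho}]&\ls(\rho/r)^{\gamma'}N_r&&(\rho\le r),\\
[(v-u)_{0,\rho}]&\ls(r/\rho)^{\gamma'}N_r+C_u\rho^{\gamma'}&&(r\le\rho\le1),\\
[v_{0,\rho}]&\ls\rho^{-\gamma'}(C_u+N_r)&&(\rho\ge1).
\end{align*}
Also $Z(\rho)\ls C_u+|\log\rho|$, by Lemma~\ref{la:crude}. We use these bounds and \eqref{eq:qbd} to compare \eqref{eq:pos} with \eqref{eq:mono}, and obtain
\begin{equation}\label{eq:true}
\cM(r)+c_\ell\|\partial_tv_\ell\|^2_{H^{s-1}}\le C_{u,\eta}+\eta\Theta(r)+C\int_r^4\Big(\frac r\rho\Big)^{\gamma'}Z(\rho)\dl\rho .
\end{equation}

Let $\Theta^*:=\sup_{[r_0,8]}\Theta$, $L\ge1$, and $r_0\le t<e^{-L}/8$. By Lemma~\ref{la:crude}, $\int_t^{t'}Z\frac{d\rho}\rho\ls\Theta^*+\log(t'/t)$ for $t\le t'\le8$. Average the last term of \eqref{eq:true} over $r\in[2t,2e^Lt]$ with respect to $dr/r$. We find such an $r$ for which this term is at most $C(1+\Theta^*/L)$. By Lemma~\ref{la:crude} and \eqref{eq:M},
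\[
\Theta(t)\ls\Theta(r/2)+L\le C_{u,\eta,L}+C(\eta+1/L)\,\Theta^* .
\]
For larger $t$ this bound is trivial. Choosing $\eta$ small and $L$ large, we get $\Theta^*\le C_u$, independently of $r_0$.

Now \eqref{eq:true} bounds $\partial_tv_\ell$ uniformly in $r$, so that $\partial_t(\chi u)_\ell\in H^{s-1}(\R)$. The translates of this distribution tend weakly to zero. Hence every component of every tangent map is independent of $t$. \qed

\section{The Singular Set: Proof of Theorem~\ref{th:dim}}\label{s:dim}
\begin{lemma}[Compactness]\label{la:comp}
Assume \eqref{P}. Let $u_i$ be stationary in $D$ and bounded in $H^s_{loc}(D)$. If $2s\notin\N$, or if the $u_i$ are minimizing, then a subsequence converges in $H^s_{loc}(D)$.
\end{lemma}
\begin{proof}
We may assume that $u_i\to u$ weakly in $H^s_{loc}(D)$ and weakly$^*$ in $L^\infty$. For a cutoff function $\chi$ let $h_i:=(1-\Delta)^{(s-1)/2}(\chi(u_i-u))$. Along a subsequence, $\partial_ah_i\cdot\partial_bh_i\,dx\to\chi^2M_{ab}\,\nu$. Here $\nu\ge0$ is a measure independent of $\chi$, $M\ge0$ and $\operatorname{tr}M=1$. Suppose that this defect measure $\nu$ is not zero. By \eqref{eq:stress} and \eqref{eq:stat},
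\begin{equation}\label{eq:defect}
\int(I-2sM):\nabla X\,d\nu=2\cS(u,X).
\end{equation}

By Theorem~\ref{th:dich}, $\nu(B_r(x))\le Cr^m$ locally, with $C$ depending on the sequence. So by Lemma~\ref{la:mu} we can choose a Lebesgue point $x\in\operatorname{supp}\nu$ of $M$ at which the scaled energy $\Theta$ of $u$ tends to zero. By \eqref{eq:epsreg}, $\nu(B_r(x))\ge cr^m$ for small $r$.

Blow up at $x$ and take a diagonal sequence. We obtain new maps $u_i$, stationary or minimizing on domains exhausting $\R^n$, which converge weakly to a constant $p$. Their defect measure satisfies $cr^m\le\nu(B_r)\le Cr^m$, and $M$ is now constant. By \eqref{eq:defect}, $\nu$ is invariant under translations along the range of $I-2sM$. The kernel of this matrix has dimension at most $2s$, so the range has dimension at least $m$. The lower bound on $\nu(B_r)$ forces equality. In particular $2s\in\N$, and we are in the minimizing case.

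Write points as $(z,y)\in\R^m\times\R^{2s}$. Then $\nu$ is the product of $dz$ with a finite measure. By \eqref{eq:epsreg}, each point in the support of the latter is an atom of mass at least $c$. After one more blow-up, $\nu=\theta\cH^m$ on $\{y=0\}$ with $\theta>0$, and $u_i\to p$ smoothly off this plane.

We now remove a disc of large radius $R$ from $\nu$. Let $\sigma$ be the distance to the sphere $\Sigma:=\{|z|=R,\,y=0\}$. Let $\chi_0$ be smooth, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. On $\{\sigma>\frac12\}$ set
\[
w_i:=\pi\Big(p+\chi_0\Big(\frac{R^2-|z|^2}{R|y|}\Big)(u_i-p)\Big).
\]
For large $i$ this map takes values in $\cN$. It equals $p$ near the inner part of the plane, and $u_i$ near the outer part and outside a compact set.

Let $\Psi$ move points radially away from $\Sigma$, changing the distance from $\sigma$ to $\varrho(\sigma)$. Here $\varrho'>0$, $\varrho(\sigma)=1+\sqrt\sigma$ near $0$, and $\varrho(\sigma)=\sigma$ for $\sigma\ge2$. On $\{\sigma\approx2^{-j}\}$ we have $|\nabla^l\Psi|\ls2^{jl}$, and the Jacobian is comparable to $2^{j(2s+1/2)}$. Thus composition with $\Psi$, followed by a cutoff to this shell, has norm $O(2^{j(l-s-1/4)})$ on $H^l$ for integer $l$. By interpolation its norm on $H^s$ is $O(2^{-j/4})$. This is summable, uniformly in $R$.

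So $v_i:=w_i\circ\Psi$ is an admissible competitor, and it converges weakly to $p$. Its defect measure has mass $O(\theta R^{m-1})$ on $\{\sigma\le3\}$. Elsewhere it equals the restriction of $\nu$ to $\{|z|>R\}$. Hence
\[
\limsup_{i\to\infty}\mathcal E(v_i|u_i)\le\theta\,(CR^{m-1}-cR^m)<0
\]
for large $R$, which contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dim}]
Let $\mathcal C$ be the set of all limits in $H^s_{loc}(\R^n)$ of maps $u_{x_j,r_j}$, where $r_j\to0$ and the $x_j$ lie in a fixed open set $D'\Subset D$. Its elements are stationary. By Theorem~\ref{th:dich}, Lemma~\ref{la:comp} and a diagonal argument, blow-ups of $u$ at points of $D'$, and blow-ups of elements of $\mathcal C$, subconverge strongly to homogeneous elements of $\mathcal C$. By \eqref{eq:epsreg}, limits of singular points are singular.

We can therefore use Federer's reduction \cite{SU}. Let $\cH^a(\sing u\cap D')>0$. Blowing up at a point of positive upper $\cH^a_\infty$-density, we obtain a homogeneous $v\in\mathcal C$ with $\cH^a(\sing v)>0$. As long as the subspace along which $v$ is invariant has dimension $l<a$, we blow up again at such a point outside this subspace, and $l$ increases. In the end $l\ge a$, and the singular set contains an $l$-plane. Theorem~\ref{th:reg} forces $l<m$, that is, $a\le l\le n-\lfloor2s\rfloor-1$.

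If $\sing u$ has an accumulation point, then some tangent map has a singular ray, and so $m>1$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $j=\lfloor2s\rfloor+1$ and $u(z,y)=y/|y|$ on $\R^{n-j}\times\R^j$. By \eqref{eq:mellin} in dimension $j$, $\cL u=c|y|^{-2s}u$. So \eqref{eq:el} holds, and $\cS(u,X)=\cS(u,\chi(y/\rho)X)$ for a radial cutoff function $\chi$. By the symmetries of $u$, the part $X(z,0)$ of $X$ does not contribute. The rest contributes $O(\rho^{j-2s})$. Thus $u$ is stationary, and its singular set has dimension $n-\lfloor2s\rfloor-1$.
\end{remark}

\end{document}
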